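\documentclass[10pt,english]{smfart}

\usepackage[T1]{fontenc}
\usepackage[french,english]{babel}
\usepackage{amsmath,amssymb,url,smfthm}

\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Tan}{Tan}
\renewcommand{\O}{\mathcal O}
\newcommand{\KK}{\mathbb K}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cW}{\mathcal W}

\title{Dimension growth for ample line bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\alttitle{Croissance dimensionnelle pour les fibr\'es en droites amples}

\begin{document}
\def\smfbyname{}

\begin{abstract}
Let $X$ be a geometrically integral projective variety of dimension $n$ over a number field, and let $L$ be an ample line bundle on $X$. We prove that the number of rational points of $L$-height at most $B$ is always $O(B^{n+1+\epsilon})$, and that it is $O(B^{n+\epsilon})$ if $L$ has degree at least four. Both exponents are optimal, and both are predicted by the conjecture of Batyrev and Manin. They were known for globally generated line bundles, while the exponent available for an arbitrary ample line bundle was $n(n+3)/2$. The proof is a determinant method in which hyperplane sections are replaced by congruences of unequal depths. Ramsey's theorem makes the auxiliary subvariety independent of the primes, which can then be chosen where it is smooth. The divisors of degree one are counted according to their heights.
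\end{abstract}

\begin{altabstract}
Soient $X$ une vari\'et\'e projective g\'eom\'etriquement int\`egre de dimension $n$ sur un corps de nombres et $L$ un fibr\'e en droites ample sur $X$. On montre que le nombre de points rationnels de $L$-hauteur au plus $B$ est toujours $O(B^{n+1+\epsilon})$, et qu'il est $O(B^{n+\epsilon})$ si $L$ est de degr\'e au moins quatre. Ces deux exposants sont optimaux et pr\'edits par la conjecture de Batyrev et Manin. Ils \'etaient connus pour les fibr\'es engendr\'es par leurs sections, tandis que l'exposant disponible en g\'en\'eral \'etait $n(n+3)/2$. La preuve est une m\'ethode des d\'eterminants o\`u des congruences de profondeurs in\'egales remplacent les sections hyperplanes. Le th\'eor\`eme de Ramsey rend la sous-vari\'et\'e auxiliaire ind\'ependante des id\'eaux premiers, que l'on peut alors choisir l\`a o\`u elle est lisse. Les diviseurs de degr\'e un sont compt\'es selon leur hauteur.
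\end{altabstract}

\maketitle

\tableofcontents

\section{Introduction}
This article concerns upper bounds for the number of rational points on a projective variety when the height comes from an arbitrary ample line bundle. We prove the analogue of the trivial bound for every such line bundle, and the dimension growth bound as soon as its degree is at least four. The line bundle need not be very ample, and it may have no non-zero section.

Heights are taken relative to a fixed number field $K$. If the coordinates of $x=[x_0:\cdots:x_r]\in\mathbb P^r(K)$ generate the fractional ideal $\mathfrak a$, then
\[
H_K(x)=N(\mathfrak a)^{-1}\prod_{\sigma:K\hookrightarrow\mathbb C}\max_i|\sigma(x_i)|.
\]
Throughout, $X$ is a geometrically integral projective $K$-variety of dimension $n\geqslant1$, and $L$ is an ample line bundle on $X$. We fix an embedding $\iota$ of $X$ given by a power $L^{\otimes a}$, and put $H_L(x)=H_K(\iota(x))^{1/a}$. Another choice changes $H_L$ by a bounded factor. For a subvariety $Y$ of $X$, let
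\[
S(Y,L;B)=\{x\in Y(K)\mid H_L(x)\leqslant B\}.
\]
If $Y$ is closed, we write $\deg Y=L^{\dim Y}\cdot Y$, and we put $d=\deg X$. We always assume $B\geqslant2$. Implied constants may depend on $K$, $X$, $H_L$ and $\epsilon$.

\subsection{History of dimension growth}
What is known about $\#S(X,L;B)$ depends on how many sections $L$ has.

\subsubsection{}
If $L$ is very ample, a finite projection to $\mathbb P^n$ gives the trivial bound $O(B^{n+1})$. The \textit{dimension growth conjecture} of Serre \cite{Serre} and Heath-Brown \cite{HB02} lowers the exponent to $n+\epsilon$ for $d\geqslant2$. Pila \cite{Pila95} reached $n+1/d+\epsilon$ by applying the determinant method of \cite{BP89} to affine curves cut out by hyperplanes. Using the $p$-adic method of \cite{HB02}, Browning, Heath-Brown and Salberger \cite{BHS06} proved the conjecture over $\mathbb Q$ for $d\geqslant6$, and Salberger \cite{Sal23} completed the proof. We refer to \cite{PS22} for global fields, and to the preprint of Huang and Liu \cite{HL26} for the uniform version in degree three.

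\subsubsection{}
If $L$ is globally generated, it is the pullback of $\O(1)$ by a finite morphism $X\to\mathbb P^n$ of degree $d$. Dimension growth then amounts to Serre's question on thin sets of type II. Buggenhout, Cluckers, Salberger, Santens and Vermeulen \cite{BCSSV} answered it for $d\geqslant4$, and obtained the exponent $n-1+2/\sqrt d+\epsilon$ for $d=2,3$. Like \cite{BHS06,Sal23}, they use the sections of $L$ to slice the affine cone into surfaces.

\subsubsection{}
The same bounds are expected for every ample $L$. For smooth $X$, the conjecture of Batyrev and Manin \cite{BM90} bounds the growth exponent on a dense open subset in terms of the least real number $t$ for which $K_X+tL$ is pseudo-effective. By Mori theory, $t\leqslant n+1$, and $t\leqslant n$ unless $(X,L)$ is geometrically $(\mathbb P^n,\O(1))$; see \cite{Fujita87}.

In this generality even the exponent $n+1$ was not known. Passing to a very ample power $L^{\otimes a}$ multiplies the exponent by $a$, which cannot be bounded in terms of $n$. Following McKinnon \cite{McK11}, Tanimoto \cite[Theorem 1.4]{Tan20} obtained the exponent $2n\delta(X,L)+\epsilon$ on a dense open subset, where $\delta(X,L)$ measures the positivity of $L$ along the diagonal and equals $1$ for $(\mathbb P^n,\O(1))$. Brunebarbe and Maculan \cite[\S 1.3]{BM24}, building on \cite{ELV23}, proved that
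\begin{equation}\label{previous bound}
\#S(X\smallsetminus V,L;B)\ll B^{n(n+3)/(2\rho)+\epsilon}
\end{equation}
whenever $V$ is closed, $\rho\geqslant1$ is an integer, and $\deg Y\geqslant\rho^{\dim Y}$ for all integral subvarieties $Y\not\subset V$ of positive dimension. One may always take $V=\varnothing$ and $\rho=1$. To our knowledge, $n(n+3)/2$ was the best exponent valid for all ample line bundles.

\subsection{Bounds for ample line bundles}

\subsubsection{}
Our main result is proved in \S\ref{proof of main}.

\begin{theo}[Dimension growth]\label{main}
Let $X$ be a geometrically integral projective variety of dimension $n\geqslant1$ over a number field, and let $L$ be an ample line bundle of degree $d$ on $X$. For every $\epsilon>0$,
\[
\#S(X,L;B)\ll B^{n-1+\max\{1,\,2/\sqrt d\}+\epsilon}.
\]
In particular, $\#S(X,L;B)\ll B^{n+1+\epsilon}$ in all cases, and $\#S(X,L;B)\ll B^{n+\epsilon}$ if $d\geqslant4$.
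\end{theo}

The exponent $n+1$ is attained by $\mathbb P^n$. For $n\geqslant2$ and every $d\geqslant4$, the exponent $n$ is attained by a cone over a rational normal curve of degree $d$, since this cone contains linear spaces of dimension $n-1$.

The theorem falls short of the predicted exponent $n$ when $d\leqslant3$ and $(X,L)$ is not $(\mathbb P^n,\O(1))$. For $d=2,3$ it extends the exponents of \cite{BCSSV} to all ample line bundles. Our implied constants are not explicit, and we make no claim of uniformity in $X$.

\subsubsection{}
The same method gives the following estimate, proved in \S\ref{proof of weighted}.

\begin{theo}[Weighted bound]\label{weighted}
Let $t_1,\ldots,t_n\geqslant0$. Call a geometrically integral closed subvariety $Y\subset X$ of dimension $m\geqslant1$ \emph{exceptional} if
\[
t_1\cdots t_m\deg Y<(1+1/m)^m.
\]
For every $\epsilon>0$, the number of points of $S(X,L;B)$ lying on no exceptional subvariety is $O(B^{t_1+\cdots+t_n+\epsilon})$, where the constant also depends on the $t_l$.
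\end{theo}

\begin{coro}\label{linear exponent}
Let $V\subset X$ be closed, and let $\rho>0$ be real. Suppose that $\deg Y\geqslant\rho^{\dim Y}$ for every geometrically integral closed subvariety $Y\not\subset V$ of positive dimension. Then
\[
\#S(X\smallsetminus V,L;B)\ll B^{(n+3/2)/\rho+\epsilon}.
\]
\end{coro}

This improves \eqref{previous bound} for all $n\geqslant2$. The example $(\mathbb P^n,\O(\rho))$ shows that $n+3/2$ cannot be replaced by a number smaller than $n+1$.

\subsection{The role of the auxiliary primes}

\subsubsection{}
The iterated determinant method covers each residue class by an auxiliary subvariety, and then starts again on that subvariety. Its reduction may be very singular at the residue class which produced it, so the congruence already imposed may be of little use at the next step. Paying afresh in each dimension $m$ leads to the exponent $\sum_{m=1}^n(m+1)=n(n+3)/2$. To bound the multiplicity by the degree, one would need a lower bound for Seshadri constants which is conjectural even at very general points; see \cite{EKL95}.

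We impose congruences at a large but bounded number of primes, taken from an infinite pool. By Ramsey's theorem, we may assume that the dimension of the auxiliary subvariety through a given point depends only on the number of primes used. For some such number, one more prime does not lower the dimension. Exchanging the primes one at a time then shows that the subvariety does not depend on them. We are therefore free to choose them afterwards, among the primes where it is smooth.

The comparison of consecutive dimensions resembles the gap arguments in Faltings' product theorem \cite{Faltings91} and in \cite{EKL95}. We work in an ultraproduct in order to avoid keeping track of degrees, as is done in \cite{Hrushovski13,BB21}.

\subsubsection{}
At each prime we prescribe general linear forms to different depths. On the affine cone, a congruence to a total modulus $B^{1+\epsilon}$ acts as a hyperplane section. The depths $(1,\ldots,1,t,t)$ imitate the reduction to affine surfaces in \cite{BHS06,Sal23}, and they leave only the divisors of degree one. Since these divisors need not be linear spaces, the geometry of numbers does not apply to them.

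Instead, we balance the saving in the determinant method for a divisor of large height against the number of divisors of bounded height. This technique is due to Salberger \cite{Sal08,Sal23}, and Liu \cite{Liu26} carried it out for pencils of conics using heights of Cayley forms. Here we use the Pl\"ucker heights of Hilbert points.

\subsection{Organization of the article}
Section \ref{stable} constructs the auxiliary subvariety for an arbitrary set of points of polynomially bounded height. Section \ref{cone} applies the construction to the affine cone and obtains the exponent $n+1$. Section \ref{degree one} studies the divisors of degree one. Section \ref{counting} completes the proofs of the results stated above.

\section{Construction of a stable auxiliary subvariety}\label{stable}
All our estimates are proved by contradiction, starting from a sequence of sets which are too large. In this section, we attach to such a sequence a subvariety on which the evaluation determinants are highly divisible.

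\subsection{Ultraproducts}

\subsubsection{}
Let $(B_\nu)_{\nu\in\mathbb N}$ be a sequence of real numbers, at least $2$ and tending to infinity. It will be chosen anew in each proof. We fix a non-principal ultrafilter on $\mathbb N$. The words \textit{almost all $\nu$} and the symbol $\lim_\nu$ refer to this ultrafilter.

The \textit{ultraproduct} of a sequence of sets $A_\nu$ is the set $A$ of sequences $x=(x_\nu)$ with $x_\nu\in A_\nu$, two sequences being identified if they agree for almost all $\nu$. The ultraproduct $\KK$ of the constant sequence $K$ is a field containing $K$. A finite system of polynomial equations and inequations holds for elements of $\KK$ if and only if it holds for their components for almost all $\nu$. Hence, for a $K$-scheme $V$ of finite type, a point of $V(\KK)$ is a sequence of points of $V(K)$. In particular, a subspace of $\KK^D$ of dimension $M$ is the ultraproduct of subspaces of $K^D$ of dimension $M$.

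\subsubsection{}\label{Hilbert scheme}
The geometrically integral closed subschemes of $X$ of dimension $m$ and degree $e$ are parameterized by an open subscheme $\cH_{m,e}$ of the Hilbert scheme \cite[Th\'eor\`eme 12.2.4]{EGA4}. It is of finite type over $K$ by \cite[Expos\'e XIII, Corollaire 6.11]{SGA6}. Thus a geometrically integral closed subvariety $Y\subset X_\KK$ is given by a sequence of geometrically integral subvarieties $Y_\nu\subset X$ of the same dimension and degree. We have $x\in Y(\KK)$ if and only if $x_\nu\in Y_\nu(K)$ for almost all $\nu$.

\subsubsection{}
For a point $x$ of a projective space over $\KK$, put
\[
\hgt(x)=\lim_\nu\frac{\log H_K(x_\nu)}{\log B_\nu}\in[0,+\infty].
\]
For a subspace $W\subset\KK^D$, we define $\hgt(W)$ by its Pl\"ucker point. The elements $b\in\KK$ with $\hgt([1:b])<+\infty$ form a subfield $\KK_0$ containing $K$.

A sequence of finite sets $A_\nu\subset K^r$ is called \textit{moderate} if there is a constant $C$ such that all coordinates of all points of $A_\nu$ have height at most $B_\nu^C$. Its ultraproduct is then contained in $\KK_0^r$.

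\subsection{Statement of the construction}

\subsubsection{}
Let $\mathbf u=(u_1,\ldots,u_m)$ be a tuple of positive real numbers. For $M\geqslant1$, let $w_{\mathbf u}(M)$ be the minimum of $\sum_{\gamma\in\Sigma}\langle\gamma,\mathbf u\rangle$ over all subsets $\Sigma\subset\mathbb Z_{\geqslant0}^m$ of cardinality $M$. This function is non-decreasing in each $u_l$, and homogeneous of degree one in $\mathbf u$. The number of $\gamma$ with $\langle\gamma,\mathbf u\rangle\leqslant y$ is asymptotic to $y^m/(m!\,u_1\cdots u_m)$. Therefore
\begin{equation}\label{asymptotic weight}
w_{\mathbf u}(M)\sim\frac m{m+1}\,(m!\,u_1\cdots u_m)^{1/m}M^{1+1/m}\qquad(M\to\infty).
\end{equation}

\subsubsection{}
The rest of this section proves the following result.

\begin{theo}\label{key}
Let $t_1,\ldots,t_r\geqslant0$ and $\alpha>t_1+\cdots+t_r$. Let $(A_\nu)$ be a moderate sequence of subsets of $K^r$ with $\#A_\nu\geqslant B_\nu^\alpha$ for all $\nu$, and let $A$ be its ultraproduct. Then there exist a geometrically integral closed subvariety $Z\subset\mathbb A^r_\KK$ of dimension $m\geqslant1$, a subset $F\subset A\cap Z(\KK)$ which is Zariski dense in $Z$, and real numbers $u_l>t_l$ for $1\leqslant l\leqslant m$, with the following property.

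Let $y_1,\ldots,y_M\in F$. For almost all $\nu$, there is a non-zero ideal $\q_\nu\subset\O_K$ with
\[
N(\q_\nu)\geqslant B_\nu^{w_{\mathbf u}(M)}
\]
such that, at every prime $\p$ dividing $\q_\nu$, the points $y_{1,\nu},\ldots,y_{M,\nu}$ are integral and
\[
\ord_\p\det\big(f_k(y_{k',\nu})\big)_{1\leqslant k,k'\leqslant M}\geqslant\ord_\p\q_\nu
\]
for all $f_1,\ldots,f_M\in\O_K[T_1,\ldots,T_r]$.
\end{theo}

\subsection{Partitions by congruences}

\subsubsection{}
Choose $\delta>0$ and positive integers $Q,\lambda_0$ such that
\[
\Big(1+\frac r{\lambda_0}\Big)\Big(\sum_{l=1}^r(t_l+\delta)+\frac{2r}Q\Big)<\alpha.
\]
Put $a_l=\lceil Q(t_l+\delta)\rceil$ and $\eta=1/(Q\lambda_0)$. Then
\begin{equation}\label{parameters}
\lambda_0\eta a_l\geqslant t_l+\delta,\qquad(\lambda_0+r)\,\eta\,(r+a_1+\cdots+a_r)<\alpha.
\end{equation}

List the prime ideals of $\O_K$ by non-decreasing norm, and let $\p_{j,\nu}$ be the $j$-th one of norm greater than $B_\nu^\eta$. For fixed $j$, the prime ideal theorem gives $N(\p_{j,\nu})\leqslant2B_\nu^\eta$ for large $\nu$. We say that $b\in\KK$ is a \textit{unit at $\p_j$} if $\ord_{\p_{j,\nu}}b_\nu=0$ for almost all $\nu$.

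\begin{lemm}\label{few bad primes}
A non-zero element $b\in\KK_0$ is a unit at $\p_j$ for all but finitely many $j$.
\end{lemm}
\begin{proof}
If this fails for $k$ values of $j$, then $H_K([1:b_\nu])^2\geqslant B_\nu^{k\eta}$ for almost all $\nu$. Hence $k\eta\leqslant2\hgt([1:b])$.
\end{proof}

We also need a supply of coordinate systems. Enumerate the non-zero polynomials over $\mathbb Q$ in the entries of an $r\times r$ matrix, and choose an integer matrix $G_i$ at which the first $i$ of them do not vanish. By expanding coefficients in a $\mathbb Q$-basis of $\KK$, we see that a non-zero polynomial over $\KK$ also vanishes at only finitely many $G_i$. Let $z_{i,1},\ldots,z_{i,r}$ be the linear forms given by the rows of $G_i$.

\subsubsection{}
By a \textit{partition} we mean a sequence $\cP=(\cP_\nu)$, where $\cP_\nu$ is a partition of $A_\nu$. Its parts are called \textit{cells}.

A \textit{block} is a pair $b=(i,j)$ of positive integers. It defines a partition $\cP_b$ as follows. Write $\p=\p_{j,\nu}$. The points of $A_\nu$ which are not integral at $\p$, if there are any, form one cell. Two points $y,y'$ which are integral at $\p$ lie in the same cell if and only if
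\begin{equation}\label{congruences}
y\equiv y'\bmod\p,\qquad z_{i,l}(y)\equiv z_{i,l}(y')\bmod\p^{a_l}\quad(1\leqslant l\leqslant r).
\end{equation}
Thus $\cP_{b,\nu}$ has $O(B_\nu^{\eta(r+a_1+\cdots+a_r)})$ cells.

For a partition $\cP$ and an integer $k\geqslant1$, we define a refinement $\cP^{(k)}$. Given a cell $E$ of $\cP_\nu$, let $I_k(E)$ be the space of polynomials of degree at most $k$ which vanish on $E$. We divide $E$ into at most $r+1$ cells according to the value of
\[
y\longmapsto\dim\{\mathrm df(y)\mid f\in I_k(E)\}.
\]

\subsubsection{}
Let $c$ be a non-empty set of at most $\lambda_0+r$ blocks, and let $\cP_c$ be the common refinement of the $\cP_b$ with $b\in c$. Let $\cF_c$ be the smallest family of partitions which contains these $\cP_b$ and is stable under two operations: taking the common refinement of two partitions, and passing from $\cP$ to any $\cP^{(k)}$. This family is countable, and it increases with $c$.

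\begin{lemm}\label{choice of x}
There is a point $x\in A$ with the following property. For every $c$ as above and every $\cP\in\cF_c$, the ultraproduct $\cP(x)\subset A$ of the cells containing the points $x_\nu$ is infinite.
\end{lemm}
\begin{proof}
Let $\cP\in\cF_c$. By induction on the construction of $\cP$, the number of cells of $\cP_\nu$ meeting a given cell of $\cP_{c,\nu}$ is bounded independently of that cell and of $\nu$. By \eqref{parameters}, the partition $\cP_\nu$ therefore has $o(\#A_\nu)$ cells as $\nu\to\infty$.

Enumerate the countable union of the families $\cF_c$. For fixed $k$, only $o(\#A_\nu)$ points of $A_\nu$ lie in a cell of cardinality at most $k$ of one of the first $k$ partitions. So we can choose $k_\nu\to\infty$ and, for large $\nu$, a point $x_\nu$ outside these cells for $k=k_\nu$. For each $\cP$, the cardinality of the cell of $x_\nu$ then tends to infinity.
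\end{proof}

We fix such a point $x$ until the end of the section.

\subsection{Independence of the primes}

\subsubsection{}
Consider the Zariski closures in $\mathbb A^r_\KK$ of the sets $\cP(x)$ with $\cP\in\cF_c$. Since $\mathbb A^r_\KK$ is Noetherian and $\cF_c$ is stable under common refinements, one of them is contained in all the others. We denote it by $V_c$ and give it the reduced structure.

\begin{lemm}\label{locus}
The point $x$ is a smooth point of $V_c$. The irreducible component $Z_c$ of $V_c$ through $x$ is geometrically integral and has positive dimension, and $\cP_c(x)\cap Z_c(\KK)$ is dense in $Z_c$. If $c\subset c'$, then $Z_{c'}\subset Z_c$.
\end{lemm}
\begin{proof}
Choose $\cP\in\cF_c$ refining $\cP_c$ such that $\cP(x)$ is dense in $V_c$. Choose $k$ such that the ideal of $V_c$ is generated in degrees at most $k$. Let $E_\nu$ be the cell of $x_\nu$ in $\cP_\nu$. A polynomial $f=(f_\nu)$ of degree at most $k$ vanishes on $\cP(x)$ if and only if $f_\nu\in I_k(E_\nu)$ for almost all $\nu$. Consequently,
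\[
\cP^{(k)}(x)=\{y\in\cP(x)\mid\dim\Tan_yV_c=\dim\Tan_xV_c\},
\]
where $\Tan$ denotes the Zariski tangent space. By minimality, this set is still dense in $V_c$. As $\KK$ has characteristic zero, it therefore meets every irreducible component at a smooth point of $V_c$. Hence all components have dimension $\dim\Tan_xV_c$, and $V_c$ is smooth at $x$. This dimension is positive because $\cP(x)$ is infinite.

In particular, only one component $Z_c$ passes through $x$. It has a smooth rational point, so it is geometrically integral. Since $\cP(x)$ is dense in $V_c$, its intersection with $Z_c$ is dense in $Z_c$.

If $c\subset c'$, then $V_{c'}\subset V_c$. The irreducible variety $Z_{c'}$ lies in a component of $V_c$ containing $x$, which must be $Z_c$.
\end{proof}

\subsubsection{}
Let $\Omega$ be a set of positive integers. A \textit{chain of length $\lambda$ in $\Omega$} is a set of blocks $(i_1,j_1),\ldots,(i_\lambda,j_\lambda)$ with entries in $\Omega$ and
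\[
i_1<j_1<i_2<j_2<\cdots<i_\lambda<j_\lambda.
\]
Such chains correspond bijectively to the subsets of $\Omega$ of cardinality $2\lambda$.

\begin{prop}\label{independence}
There are an infinite set $\Omega$, an integer $\lambda$ with $\lambda_0\leqslant\lambda<\lambda_0+r$, and a variety $Z$ such that $Z_c=Z$ for every chain $c$ of length $\lambda$ in $\Omega$.
\end{prop}
\begin{proof}
Colour a chain $c$ by $\dim Z_c\in\{1,\ldots,r\}$. Applying the infinite Ramsey theorem $r+1$ times, we find an infinite set $\Omega$ such that, for each $\lambda_0\leqslant\lambda\leqslant\lambda_0+r$, all chains of length $\lambda$ in $\Omega$ have the same colour $m(\lambda)$. By Lemma \ref{locus}, the function $m(\lambda)$ is non-increasing. Hence $m(\lambda)=m(\lambda+1)$ for some $\lambda$ with $\lambda_0\leqslant\lambda<\lambda_0+r$.

Suppose that a chain $c'$ of length $\lambda+1$ in $\Omega$ contains a chain $c$ of length $\lambda$. Then $Z_{c'}\subset Z_c$ are integral varieties of the same dimension, so they are equal. It follows that a chain of length $\lambda$ keeps its variety when we append a block at the end and delete its first block.

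Given two chains of length $\lambda$ in $\Omega$, choose a third whose entries exceed those of both. Each of the first two is transformed into the third by $\lambda$ such moves. The three varieties therefore coincide.
\end{proof}

\subsection{Divisibility of determinants}
We now choose the chain in terms of the variety $Z$.

\begin{proof}[Proof of Theorem \ref{key}]
Let $\Omega,\lambda,Z$ be as in Proposition \ref{independence}. Put $m=\dim Z$ and $u_l=t_l+\delta$.

\textbf{I. Choice of the chain. --} The variety $Z$ is the closure of a subset of $\KK_0^r$. In each degree, its ideal is thus defined by linear equations over $\KK_0$, so it is generated by polynomials over $\KK_0$. Since $Z$ is smooth at $x$, we can choose $P_1,\ldots,P_{r-m}$ among these generators with linearly independent differentials at $x$. For a matrix $G$ with rows $z_1,\ldots,z_r$, put
\[
J(G)=\det\big(\mathrm dP_1(x),\ldots,\mathrm dP_{r-m}(x),z_1,\ldots,z_m\big).
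\]
This is a non-zero polynomial in the entries of $G$, with coefficients in $\KK_0$. Hence $J(G_i)\neq0$ for all but finitely many $i$.

Call a block $(i,j)$ \textit{good} if $J(G_i)$, the non-zero coordinates of $x$ and the non-zero coefficients of $P_1,\ldots,P_{r-m}$ are all units at $\p_j$. If $J(G_i)\neq0$, then $(i,j)$ is good for all but finitely many $j$, by Lemma \ref{few bad primes}. Choosing $i_1,j_1,i_2,j_2,\ldots$ successively, we obtain a chain $c$ of length $\lambda$ in $\Omega$ all of whose blocks are good. Since $Z_c=Z$, the set
\[
F=\cP_c(x)\cap Z(\KK)
\]
is dense in $Z$.

\textbf{II. The estimate at one prime. --} Let $y_1,\ldots,y_M\in F$ and $(i,j)\in c$. What follows holds for almost all $\nu$. We omit the index $\nu$, and write $\O_\p$ for the completion of $\O_K$ at $\p=\p_{j,\nu}$.

The point $x$ is integral at $\p$. Hence so is each $y_k$, and the pair $x,y_k$ satisfies \eqref{congruences}. Put $\zeta_l=z_{i,l}-z_{i,l}(x)$. The polynomials
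\[
P_1,\ldots,P_{r-m},\zeta_1,\ldots,\zeta_m
\]
have coefficients in $\O_\p$ and vanish at $x$, and their Jacobian determinant at $x$ is a unit. By the formal inverse function theorem, every $f\in\O_K[T_1,\ldots,T_r]$ is a power series in these $r$ polynomials with coefficients in $\O_\p$. We may evaluate this identity at any point congruent to $x$ modulo $\p$. As $P_1,\ldots,P_{r-m}$ vanish at the $y_k$, we get
\[
f(y_k)=\sum_{\gamma\in\mathbb Z_{\geqslant0}^m}c_\gamma(f)\,\zeta_1(y_k)^{\gamma_1}\cdots\zeta_m(y_k)^{\gamma_m},
\]
where $c_\gamma(f)\in\O_\p$ does not depend on $k$.

Put $\mathbf a=(a_1,\ldots,a_m)$. By \eqref{congruences}, the term indexed by $\gamma$ has order at least $\langle\gamma,\mathbf a\rangle$. Expand $\det(f_k(y_{k'}))$ by multilinearity in its rows. A term of this expansion vanishes unless it involves $M$ distinct exponents $\gamma$. The determinant thus has order at least $w_{\mathbf a}(M)$ at $\p$.

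\textbf{III. Conclusion. --} The blocks of $c$ give $\lambda$ distinct primes. Take
\[
\q_\nu=\prod_{(i,j)\in c}\p_{j,\nu}^{\,w_{\mathbf a}(M)}.
\]
By \eqref{parameters}, we have $\lambda\eta\,w_{\mathbf a}(M)\geqslant w_{\mathbf u}(M)$. Hence $N(\q_\nu)\geqslant B_\nu^{w_{\mathbf u}(M)}$.
\end{proof}

\section{Determinants on the affine cone}\label{cone}
In this section, we lift the rational points of $X$ to integral points of its affine cone and apply Theorem \ref{key} to the lifts.

\subsection{Integral points on the cone}

\subsubsection{}
Let $R=\bigoplus_{k\geqslant0}R_k$, where $R_k=H^0(X,L^{\otimes k})$, and write $R_{\leqslant k}=R_0\oplus\cdots\oplus R_k$. The $K$-algebra $R$ is finitely generated, and $U=\spec R$ is geometrically integral of dimension $n+1$. Let $o$ be its vertex. Then $U\smallsetminus\{o\}$ is the complement of the zero section in the total space of $L^\vee$. We denote its projection to $X$ by $\pi$.

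\begin{lemm}\label{lifting}
There are homogeneous generators $g_1,\ldots,g_r$ of $R$, of positive degrees, with the following property. Every $x\in S(X,L;B)$ is the image of a point $\xi\in U(K)\smallsetminus\{o\}$ such that
\[
g_l(\xi)\in\O_K,\qquad|\sigma(g_l(\xi))|\ll B^{\deg(g_l)/[K:\mathbb Q]}
\]
for all $l$ and all $\sigma:K\hookrightarrow\mathbb C$.
\end{lemm}
\begin{proof}
Write $L$ as a difference of two very ample line bundles, and take the closure of $X$ in the corresponding product of projective spaces over $\O_K$. This gives a flat projective model on which $L$ extends to a Hermitian line bundle $\overline{\mathcal L}$. A point $x\in X(K)$ extends to a section of the model, and $x^*\overline{\mathcal L}$ has Arakelov degree $\log H_L(x)+O(1)$. If $H_L(x)\leqslant B$, Minkowski's theorem provides a non-zero $\xi\in x^*\mathcal L^\vee$ with $\|\xi\|_\sigma\ll B^{1/[K:\mathbb Q]}$ for every $\sigma$.

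Take any finite set of homogeneous generators of positive degrees. After multiplication by positive integers, they extend to sections of the powers of $\mathcal L$. For such a section $g$ of degree $k$, the value $g(\xi)=\langle g(x),\xi^{\otimes k}\rangle$ lies in $\O_K$, and $|\sigma(g(\xi))|\ll\|\xi\|_\sigma^k$.
\end{proof}

We embed $U$ in $\mathbb A^r_K$ by these generators, so that $r\geqslant n+1$. Below, a \textit{monomial} is a monomial in the $g_l$, and its degree is its degree in $R$. We fix a basis of $R$ consisting of monomials.

\subsubsection{}
For a closed subvariety $Y\subset X_\KK$, let $\widehat Y\subset U_\KK$ be the closure of $\pi^{-1}(Y)$. Let
\[
W_k(Y)\subset R_{\leqslant k}^\vee\otimes_K\KK
\]
be the annihilator of the elements vanishing on $\widehat Y$. Our basis of $R$ gives a meaning to $\hgt W_k(Y)$.

Let $Z\subset U_\KK$ be a geometrically integral closed subvariety of dimension $m\geqslant1$. Its \textit{base} is the closure $Y$ of $\pi(Z\smallsetminus\{o\})$, which is geometrically integral. Either $\dim Y=m$, or $\dim Y=m-1$ and $Z=\widehat Y$. Let $\chi_Z(k)$ be the dimension of the image of $R_{\leqslant k}\otimes_K\KK$ in the coordinate ring $\KK[Z]$.

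\begin{lemm}\label{Hilbert function}
As $k\to\infty$, we have $\chi_Z(k)\geqslant(\deg Y+o(1))\,k^m/m!$, with equality if $Z=\widehat Y$.
\end{lemm}
\begin{proof}
A homogeneous element vanishes on $Z$ if and only if the corresponding section vanishes on $Y$. By Serre's vanishing theorem and the asymptotic Riemann--Roch theorem, the image of $R_k\otimes_K\KK$ in $\KK[Z]$ has dimension
\[
(\deg Y+o(1))\frac{k^{\dim Y}}{(\dim Y)!}.
\]
This proves the lemma when $\dim Y=m$. If $Z=\widehat Y$, its ideal is homogeneous, and we sum these dimensions over the degrees up to $k$.
\end{proof}

\subsection{Degree and height of the auxiliary subvariety}

\subsubsection{}
The following proposition is the form in which we use Theorem \ref{key} on the cone.

\begin{prop}\label{cone inequality}
Let $t_1,\ldots,t_{n+1}\geqslant0$ and $\alpha>t_1+\cdots+t_{n+1}$. Let $E_\nu\subset S(X,L;B_\nu)$ satisfy $\#E_\nu\geqslant B_\nu^\alpha$ for all $\nu$, and let $E$ be the ultraproduct of these sets. Then there is a geometrically integral closed subvariety $Z\subset U_\KK$ of dimension $m\geqslant1$, with base $Y$, such that $E\cap Y(\KK)$ is dense in $Y$ and
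\begin{equation}\label{degree inequality}
t_1\cdots t_m\deg Y<1.
\end{equation}
If moreover $Z=\widehat Y$ and $\deg Y=1$, then
\begin{equation}\label{height inequality}
\limsup_{k\to\infty}\frac{(m+1)!}{k^{m+1}}\hgt W_k(Y)<m\big(1-(t_1\cdots t_m)^{1/m}\big).
\end{equation}
\end{prop}
\begin{proof}
Lift each point of $E_\nu$ by Lemma \ref{lifting}. The lifts form a moderate sequence of subsets of $\O_K^r$. Apply Theorem \ref{key} with $t_l=0$ for $l>n+1$, and let $Z,F,\mathbf u$ be its output. Since $F$ is dense in $Z$, we have $Z\subset U_\KK$, and $\pi(F)\subset E$ is dense in $Y$.

\textbf{I. The basic inequality. --} Let $f_1,\ldots,f_D$ be monomials whose restrictions to $Z$ span a space of dimension $M$. Let $W\subset\KK^D$ be spanned by the vectors $(f_1(y),\ldots,f_D(y))$ with $y\in F$. By density, $\dim W=M$. Choose $y_1,\ldots,y_M\in F$ giving a basis of $W$. The Pl\"ucker coordinates of $W$ are the minors
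\[
\Delta_I=\det\big(f_i(y_j)\big)_{i\in I,\,1\leqslant j\leqslant M},\qquad\#I=M.
\]
Call $I$ \textit{admissible} if $(f_i)_{i\in I}$ is linearly independent on $Z$. Otherwise $\Delta_I=0$.

For almost all $\nu$, every $\Delta_{I,\nu}$ belongs to $\q_\nu$. By Lemma \ref{lifting}, we also have
\[
|\sigma(\Delta_{I,\nu})|\ll B_\nu^{\sum_{i\in I}\deg f_i/[K:\mathbb Q]}
\]
with a constant independent of $\nu$. The definition of $H_K$ now gives
\begin{equation}\label{basic inequality}
\hgt(W)+w_{\mathbf u}(M)\leqslant\max_{I\text{ admissible}}\ \sum_{i\in I}\deg f_i.
\end{equation}

\textbf{II. The degree. --} Choose monomials $f_1,f_2,\ldots$ which are linearly independent on $Z$, such that for each $k$ the first $\chi_Z(k)$ of them have degree at most $k$. By Lemma \ref{Hilbert function},
\[
\deg f_i\leqslant(1+o(1))\,(m!\,i/\deg Y)^{1/m}\qquad(i\to\infty).
\]
Applying \eqref{basic inequality} to $f_1,\ldots,f_M$, we obtain
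\[
w_{\mathbf u}(M)\leqslant(1+o(1))\,\frac m{m+1}\,(m!/\deg Y)^{1/m}M^{1+1/m}.
\]
Comparison with \eqref{asymptotic weight} gives $u_1\cdots u_m\deg Y\leqslant1$. Since $u_l>t_l$, this proves \eqref{degree inequality}.

\textbf{III. The height. --} Suppose that $Z=\widehat Y$ and $\deg Y=1$. Take for $f_1,\ldots,f_D$ the fixed basis of $R_{\leqslant k}$. Then $W=W_k(Y)$ and $M=\chi_Z(k)\sim k^m/m!$. As the ideal of $Z$ is homogeneous, an admissible set contains exactly $\chi_Z(j)-\chi_Z(j-1)$ monomials of degree $j$. This number is asymptotic to $j^{m-1}/(m-1)!$. Hence the right-hand side of \eqref{basic inequality} is asymptotic to $m\,k^{m+1}/(m+1)!$, whereas \eqref{asymptotic weight} gives
\[
w_{\mathbf u}(M)\sim m\,(u_1\cdots u_m)^{1/m}\frac{k^{m+1}}{(m+1)!}.
\]
Using $u_l>t_l$ again, we obtain \eqref{height inequality}.
\end{proof}

\subsubsection{}
This already gives the case $d=1$ of Theorem \ref{main}.

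\begin{coro}\label{trivial bound}
For every $\epsilon>0$, we have $\#S(X,L;B)\ll B^{n+1+\epsilon}$.
\end{coro}
\begin{proof}
Otherwise there is a sequence $B_\nu\to\infty$ with $\#S(X,L;B_\nu)\geqslant B_\nu^{n+1+\epsilon}$. Proposition \ref{cone inequality}, applied with $t_1=\cdots=t_{n+1}=1$, gives a subvariety $Y$ with $\deg Y<1$. But $\deg Y$ is a positive integer, because $L$ is an ample line bundle.
\end{proof}

\section{Divisors of degree one}\label{degree one}
In this section, we assume $d\geqslant2$. We show that the divisors of degree one vary in families of dimension at most one, and we count the points on those of small height.

\subsection{The parameter space}

\subsubsection{}
Let $\cH=\cH_{n-1,1}$ be the scheme defined in \S\ref{Hilbert scheme}. We write $Y_s$ for the divisor corresponding to a point $s$ of $\cH$.

\begin{lemm}\label{dimension of family}
We have $\dim\cH\leqslant1$.
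\end{lemm}
\begin{proof}
If $n=1$, then $\cH=X$. Suppose $n\geqslant2$. We work over $\overline K$, and assume that $\cH$ contains an integral locally closed surface $\Sigma$. Let $\mu:X'\to X$ be a projective resolution of singularities which is an isomorphism over a dense open subset $X^\circ$. The line bundle $L'=\mu^*L$ is nef.

After shrinking $\Sigma$, every $Y_s$ with $s\in\Sigma$ meets $X^\circ$, and the strict transforms $Y'_s$ form a flat family. They are therefore numerically equivalent. The variety of pairs $(x,s)$ with $s\in\Sigma$ and $x\in Y_s\cap X^\circ$ has dimension $n+1$. Hence some point of $X^\circ$ lies on two distinct members $Y_{s_1}$ and $Y_{s_2}$.

The intersection $Y'_{s_1}\cap Y'_{s_2}$ has pure dimension $n-2$, and one of its components meets $X^\circ$. That component has $L'$-degree at least $1$, and the others have non-negative $L'$-degree. Putting $Y'=Y'_{s_1}$, we get
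\[
Y'^{\,2}\cdot L'^{\,n-2}=Y'_{s_1}\cdot Y'_{s_2}\cdot L'^{\,n-2}\geqslant1.
\]
On the other hand, the Hodge index theorem gives
\[
(Y'\cdot L'^{\,n-1})^2\geqslant(Y'^{\,2}\cdot L'^{\,n-2})\,(L'^{\,n}).
\]
Indeed, for an ample class in place of $L'$ this follows by restriction to a complete intersection surface, and the nef case follows by passing to the limit. Thus $1\geqslant d$, a contradiction.
\end{proof}

\subsubsection{}\label{parameter curves}
By Lemma \ref{dimension of family}, the set $\cH(K)$ is the union of a finite set $\cH_0$ and of the sets $\Gamma^\circ(K)$, where $\Gamma^\circ$ runs over finitely many smooth integral locally closed curves in $\cH$, each having a rational point. These curves are geometrically integral.

Fix one of them, and let $\Gamma$ be its smooth projective model. Let $H_\Gamma\geqslant1$ be a height attached to a line bundle of degree one on $\Gamma$. Corollary \ref{trivial bound} gives
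\begin{equation}\label{number of divisors}
\#\{s\in\Gamma(K)\mid H_\Gamma(s)\leqslant y\}\ll y^{2+\epsilon}\qquad(y\geqslant1).
\end{equation}
For $s\in\Gamma^\circ(\KK)$, put
\[
\tau(s)=\lim_\nu\frac{\log H_\Gamma(s_\nu)}{\log B_\nu}\in[0,+\infty].
\]

\subsection{Heights of Hilbert points}
The height of $Y_s$ grows at least $d$ times as fast as that of the parameter $s$.

\begin{lemm}\label{height of member}
For every $s\in\Gamma^\circ(\KK)$,
\[
\liminf_{k\to\infty}\frac{(n+1)!}{k^{n+1}}\hgt W_k(Y_s)\geqslant d\,\tau(s).
\]
\end{lemm}
\begin{proof}
We may assume $\tau(s)>0$. A proper closed subset of $\Gamma$ has only finitely many $K$-points, so $s$ lies over the generic point of $\Gamma$.

The construction of $W_k$, applied to the generic member of the family, defines a $K(\Gamma)$-point of a Grassmannian. This point extends to a morphism $\phi_k$ from $\Gamma$ to the Grassmannian, and $\phi_k(s)=W_k(Y_s)$. Let $\cW\subset R_{\leqslant k}^\vee\otimes_K\O_\Gamma$ be the corresponding subbundle. Its rank $M$ is $O(k^n)$ by Lemma \ref{Hilbert function}. The degree of $\phi_k$ in the Pl\"ucker embedding is $e_k=\deg\cW^\vee$.

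The natural map $R_{\leqslant k}\to H^0(\Gamma,\cW^\vee)$ is injective. Indeed, the homogeneous components of an element of its kernel vanish on the generic member. That member dominates $X$, since the family contains infinitely many divisors.

The bundle $\cW^\vee$ is globally generated. Hence there is an injection $\O_\Gamma^{\oplus M}\to\cW^\vee$, and its cokernel has length $e_k$. It follows that $\dim H^0(\Gamma,\cW^\vee)\leqslant M+e_k$. Therefore
\[
e_k\geqslant\dim R_{\leqslant k}-M=(d+o(1))\frac{k^{n+1}}{(n+1)!}.
\]

Finally, on a smooth projective curve, the ratio of two logarithmic heights tends to the ratio of the degrees as the ample height in the denominator tends to infinity \cite[Proposition B.3.5]{HS00}. For large $k$, this gives $\hgt W_k(Y_s)=e_k\tau(s)$.
\end{proof}

\begin{coro}\label{gain from height}
In the situation of Proposition \ref{cone inequality}, suppose that $t_1\cdots t_n>0$ and that $Z=\widehat{Y_s}$ with $s\in\Gamma^\circ(\KK)$. Then
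\[
d\,\tau(s)<-\log(t_1\cdots t_n).
\]
\end{coro}
\begin{proof}
Here $m=n$. Combine \eqref{height inequality} with Lemma \ref{height of member}, and use the inequality $n(1-y^{1/n})\leqslant-\log y$, valid for $y>0$.
\end{proof}

\subsection{Points on the divisors of small height}

\subsubsection{}
We first bound the number of points on a single divisor.

\begin{prop}\label{one divisor}
Let $\tau\geqslant0$ and $\epsilon>0$. For all $B\geqslant2$ and all $s\in\Gamma^\circ(K)$ with $H_\Gamma(s)\geqslant B^\tau$, we have
\[
\#S(Y_s,L;B)\ll B^{n-1+\exp(-d\tau)+\epsilon},
\]
where the constant may depend on $\tau$ but not on $s$.
\end{prop}
\begin{proof}
Put $\alpha=n-1+\exp(-d\tau)+\epsilon$. If the assertion fails, there are $B_\nu$ and $s_\nu$ with $H_\Gamma(s_\nu)\geqslant B_\nu^\tau$ such that the set $E_\nu=S(Y_{s_\nu},L;B_\nu)$ has at least $(\nu+1)B_\nu^\alpha$ elements. By Northcott's theorem, $B_\nu\to\infty$. The point $s=(s_\nu)$ satisfies $\tau(s)\geqslant\tau$.

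Apply Proposition \ref{cone inequality} with
\[
t_1=\cdots=t_{n-1}=1,\qquad t_n=\exp(-d\tau),\qquad t_{n+1}=0.
\]
Since $E\subset Y_s(\KK)$ and $E\cap Y(\KK)$ is dense in $Y$, we have $Y\subset Y_s$, and hence $m\leqslant n$. The inequality \eqref{degree inequality} excludes $m<n$. Thus $m=n$ and $Z=\widehat{Y_s}$. Corollary \ref{gain from height} now gives $\tau(s)<\tau$, a contradiction.
\end{proof}

\subsubsection{}\label{definition of t}
Put
\[
t=\max\Big\{\frac12,\frac1{\sqrt d}\Big\},\qquad\tau_0=\frac1d\log\frac1t.
\]

\begin{coro}\label{small divisors}
For every $\epsilon>0$,
\[
\sum_{\substack{s\in\Gamma^\circ(K)\\H_\Gamma(s)\leqslant B^{\tau_0}}}\#S(Y_s,L;B)\ll B^{n-1+2t+\epsilon}.
\]
\end{coro}
\begin{proof}
Cover $[0,\tau_0]$ by finitely many intervals $[\tau,\tau+\epsilon]$ with $0\leqslant\tau\leqslant\tau_0$. By \eqref{number of divisors} and Proposition \ref{one divisor}, the points $s$ with $B^\tau\leqslant H_\Gamma(s)\leqslant B^{\tau+\epsilon}$ contribute
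\[
\ll B^{n-1+2\tau+\exp(-d\tau)+O(\epsilon)}.
\]
The function $2\tau+\exp(-d\tau)$ is convex. Its value at $0$ is $1\leqslant2t$. Since $1/d\leqslant t^2$ and $t\log(1/t)\leqslant1/2$, its value at $\tau_0$ is
\[
\frac2d\log\frac1t+t\leqslant2t^2\log\frac1t+t\leqslant2t.
\]
It is therefore at most $2t$ on $[0,\tau_0]$. We conclude by decreasing $\epsilon$.
\end{proof}

\section{Counting rational points}\label{counting}
We now prove the results stated in the introduction.

\subsection{Dimension growth}\label{proof of main}

\begin{proof}[Proof of Theorem \ref{main}]
By Corollary \ref{trivial bound}, we may assume $d\geqslant2$. We keep the notation of \S\ref{parameter curves} and \S\ref{definition of t}. The exponent to be proved is $n-1+2t+\epsilon$.

Remove from $S(X,L;B)$ the points lying on a divisor $Y_s$ of one of the following two kinds: either $s\in\cH_0$, or $s\in\Gamma^\circ(K)$ and $H_\Gamma(s)\leqslant B^{\tau_0}$ for one of the finitely many curves $\Gamma^\circ$. Denote the remaining set by $S'(B)$. Each divisor of the first kind contributes $O(B^{n+\epsilon})$ points. This is Corollary \ref{trivial bound} in dimension $n-1$, and it is obvious if $n=1$. By Corollary \ref{small divisors}, those of the second kind contribute $O(B^{n-1+2t+\epsilon})$ points in total. Since $2t\geqslant1$, it remains to bound $\#S'(B)$.

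Suppose that $\#S'(B_\nu)\geqslant B_\nu^\alpha$ for some $\alpha>n-1+2t$ and some sequence $B_\nu\to\infty$. Apply Proposition \ref{cone inequality} to $E_\nu=S'(B_\nu)$, with
\[
t_1=\cdots=t_{n-1}=1,\qquad t_n=t_{n+1}=t.
\]
If $m\leqslant n-1$, then \eqref{degree inequality} reads $\deg Y<1$, which is impossible. If $m=n+1$, then $Y=X_\KK$ and \eqref{degree inequality} reads $dt^2<1$, contrary to the definition of $t$. Hence $m=n$ and $\deg Y<1/t\leqslant2$, so that $\deg Y=1$. As $d\geqslant2$, we have $Y\neq X_\KK$. Thus $Y=Y_s$ for some $s\in\cH(\KK)$, and $Z=\widehat{Y_s}$.

The divisor $Y_s$ contains a point $x\in E$. For almost all $\nu$, the divisor $Y_{s_\nu}$ therefore contains the point $x_\nu\in S'(B_\nu)$, and so it is of neither of the two kinds above. Hence there is a curve $\Gamma^\circ$ such that $s_\nu\in\Gamma^\circ(K)$ and $H_\Gamma(s_\nu)>B_\nu^{\tau_0}$ for almost all $\nu$. This gives $\tau(s)\geqslant\tau_0$. But Corollary \ref{gain from height} gives
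\[
d\,\tau(s)<\log(1/t)=d\,\tau_0.
\]
This contradiction completes the proof.
\end{proof}

\subsection{The weighted bound}\label{proof of weighted}
Here we apply Theorem \ref{key} to an affine chart of $X$, without passing to the cone.

\begin{proof}[Proof of Theorem \ref{weighted}]
View $X$ in $\mathbb P^r$ through the embedding $\iota$ given by $L^{\otimes a}$. Suppose that the assertion fails. After passing to a subsequence and permuting the coordinates, we find $\alpha>t_1+\cdots+t_n$, a sequence $B_\nu\to\infty$, and sets $A_\nu\subset S(X,L;B_\nu)$ with $\#A_\nu\geqslant B_\nu^\alpha$ which lie in the chart $T_0\neq0$ and meet no exceptional subvariety.

We identify this chart with $\mathbb A^r$. The sequence $(A_\nu)$ is moderate. Apply Theorem \ref{key} with $t_l=0$ for $l>n$. Let $Y$ be the closure in $X_\KK$ of the resulting variety $Z$, and let $m=\dim Y$.

For large $k$, there are
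\[
M=\dim H^0(Y,L^{\otimes ak})\sim\deg Y\,\frac{(ak)^m}{m!}
\]
monomials $f_1,\ldots,f_M$ in the affine coordinates, of degree at most $k$, which are linearly independent on $Z$. Choose $y_1,\ldots,y_M\in F$ with $\Delta=\det(f_i(y_j))\neq0$. For a place $v$ of $K$, let $\|y\|_v$ be the maximum of $1$ and the absolute values of the coordinates of $y$. Then
\[
|\Delta_\nu|_v\leqslant c_v\prod_{j=1}^M\|y_{j,\nu}\|_v^k,
\]
where $c_v=M!$ at the infinite places and $c_v=1$ at the finite places.

At a prime dividing $\q_\nu$, the right-hand side equals $1$, and Theorem \ref{key} gives the stronger bound $\ord_\p\Delta_\nu\geqslant\ord_\p\q_\nu$. The product formula therefore yields
\[
N(\q_\nu)\leqslant(M!)^{[K:\mathbb Q]}\prod_{j=1}^MH_K(y_{j,\nu})^k\leqslant(M!)^{[K:\mathbb Q]}B_\nu^{akM}
\]
for almost all $\nu$. Hence $w_{\mathbf u}(M)\leqslant akM$. Letting $k\to\infty$ and using \eqref{asymptotic weight}, we obtain
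\[
t_1\cdots t_m\deg Y<u_1\cdots u_m\deg Y\leqslant(1+1/m)^m.
\]
By \S\ref{Hilbert scheme}, the variety $Y$ is thus given by a sequence of exceptional subvarieties $Y_\nu$. If $y\in F$, then $y_\nu\in A_\nu\cap Y_\nu(K)$ for almost all $\nu$. This contradicts the choice of $A_\nu$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{linear exponent}]
Take for $t_1,\ldots,t_n$ the first $n$ terms of the sequence
\[
\frac2\rho,\ \frac3{2\rho},\ \frac1\rho,\ \frac1\rho,\ \ldots
\]
Their sum is at most $(n+3/2)/\rho$. Let $Y\not\subset V$ be geometrically integral of dimension $m\geqslant1$. Then $t_1\cdots t_m\deg Y$ is at least $2$ if $m=1$, and at least $3$ if $m\geqslant2$. In both cases it is at least $(1+1/m)^m$. Every exceptional subvariety is therefore contained in $V$, and Theorem \ref{weighted} gives the result.
\end{proof}

\backmatter

\end{document}
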